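\documentclass[a4paper,11pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fq}{\F_q}
\newcommand{\Fm}{\F_{q^m}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Pt}{\Pi_2^p}
\newcommand{\AM}{\mathsf{AM}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\Gap}{\mathrm{GapCR}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\PG}{PG}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator{\Tr}{Tr}

\title{Saturating systems and the complexity of the covering radius}
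\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, over every finite field and for every constant $\gamma<2$, it is $\Pt$-hard to approximate the covering radius of a linear code within a factor $\gamma$. Guruswami, Micciancio and Regev obtained this for some constant greater than $1$ and showed that the factor $2$ lies in $\AM$. Thus $2$ is the exact threshold, unless the polynomial hierarchy collapses. We also show that deciding whether an $\Fm$-linear code has rank-metric covering radius at most $\rho$ is $\Pt$-complete for every fixed $\rho\geq2$. Both results come from constructions of saturating systems of subspaces.
\end{abstract}

\tableofcontents

\section*{Introduction}

A parity-check matrix turns a linear code into a set of projective points, and the covering radius becomes the number of these points needed to span an arbitrary point. This is the classical link between covering codes \cite{CHLL} and saturating sets. Bonini, Borello and Byrne \cite{BBB} extended it to the rank metric. In their description the rank covering radius is a saturation parameter of a $q$-system, so that a whole subspace, rather than a single column, is available at unit cost. They also observed that listing the points of the associated linear set gives a Hamming-metric code with the same covering radius. Their aim was to construct short covering codes. We construct codes whose covering radius is hard to compute, using their description for $\Fm$-linear rank-metric codes; our passage from subspaces to a Hamming-metric code is analogous to theirs.

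\bigskip

To say that a code has covering radius at most $d$ is to say that \emph{for every} word \emph{there is} a codeword within distance $d$. The problem therefore lies in $\Pt$, at the second level of the polynomial hierarchy, and McLoughlin \cite{McL} proved that it is $\Pt$-complete for binary linear codes. Its approximate version $\Gap_\gamma$ asks us to distinguish covering radius at most $d$ from covering radius greater than $\gamma d$. Guruswami, Micciancio and Regev \cite{GMR} showed that $\Gap_\gamma$ is $\NP$-hard for every constant $\gamma$, that it is $\Pt$-hard for some constant $\gamma_0>1$, and that $\Gap_2$ has an Arthur--Merlin protocol. So the problem drops in complexity somewhere between $\gamma_0$ and $2$. To the best of our knowledge, the position of this drop has remained open since their work. For lattices in the maximum norm, Haviv and Regev \cite{HR} reached the factors below $3/2$.

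In the rank metric, the covering radius has been studied through bounds and constructions \cite{GY,BR,BBB,MNV}. Hardness results are available for decoding and for the minimum distance \cite{GZ,Gab,GJV}, where the word to be decoded, if there is one, is part of the input. We know of none for the covering radius, where all words have to be considered.

Our main result is that, for $q$-ary linear codes in the Hamming metric and every fixed prime power $q$,
\begin{equation}\label{eq:main}
\Gap_\gamma \text{ is $\Pt$-hard for every constant } 1\leq\gamma<2.
\end{equation}
By the protocol of \cite{GMR}, this cannot be extended to $\gamma=2$ unless the polynomial hierarchy collapses. We obtain the same threshold for $\Fq$-linear matrix codes in the rank metric. For $\Fm$-linear rank-metric codes we classify the problem for each fixed radius: it is solvable in polynomial time for radius $1$, and $\Pt$-complete for every radius $\rho\geq2$.

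In the rank metric a system has exponentially many members, and the choice of a single member can encode a whole truth assignment. This gives the gap between $1$ and $2$ at once. In the Hamming metric the members must be listed, so we spread the assignment over many small \emph{sites}, each of which costs either $1$ or $2$. The difficulty is that every site receives its own part of the syndrome, and these parts may be completely inconsistent. We deal with this by applying list recovery to the symbols that occur frequently, and by letting every other site certify locally that its symbol is rare.

Several ingredients are borrowed. Making all vectors on a small set of coordinates available as columns is the device behind the $\NP$-hardness proof in \cite{GMR}. Conflicts between local views come from \cite{FGLSS}, and their sparsification by expanders from \cite{PY,Tre}. Probabilistically checkable proofs with alternating quantifiers were developed in \cite{CFLS,HRT}. Mossel and Umans \cite{MU} used list decoding to establish an analogous threshold at $2$ for the VC dimension.

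\bigskip

Section \ref{sec:back} collects the definitions and the results that we quote. Section \ref{sec:sat} defines saturating systems of subspaces, relates them to the covering radius, and computes the radius of the system attached to a labelling problem. Section \ref{sec:rank} treats the rank metric and Section \ref{sec:ham} proves \eqref{eq:main}. The last section gathers the results and two remaining questions.

\section{Background}\label{sec:back}

The prime power $q$ is fixed, and $[n]=\{1,\ldots,n\}$. We regard the points of $\PG(h-1,q)$ as the one-dimensional subspaces of $\Fq^h$. All reductions are deterministic, many-one and run in polynomial time. The field $\Fm$ is given by an irreducible polynomial over $\Fq$, which can be found in time polynomial in $m$ \cite{Sho}.

\subsection{Linear codes and $q$-systems}

We consider three kinds of codes, each given by its parity checks.
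\begin{enumerate}
\item A \emph{Hamming-metric code} is an $\Fq$-subspace of $\Fq^n$. The weight of a word is its number of nonzero entries.
\item A \emph{matrix code} is an $\Fq$-subspace of $\Fq^{c\times n}$. The weight of a word is its rank.
\item An \emph{$\Fm$-linear rank-metric code} is an $\Fm$-subspace of $\Fm^n$. The weight of a word is the dimension of the $\Fq$-span of its entries.
\end{enumerate}
The \emph{covering radius} of a code $\C$ is the least $\rho$ such that every coset of $\C$ contains a word of weight at most $\rho$. We write $\rho_H(\C)$ for it in the first case and $\rho_\rk(\C)$ in the other two.

An \emph{$[n,k]_{q^m/q}$ system} is an $n$-dimensional $\Fq$-subspace $\mU$ of $\Fm^k$ that spans $\Fm^k$ over $\Fm$. For an $\Fq$-subspace $E$ of $\Fm$, we let $E\,\mU$ be the $\Fq$-span of the products $\lambda u$ with $\lambda\in E$ and $u\in\mU$. The same notation is used for the product of two subspaces of $\Fm$.

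\begin{definition}
Let $\gamma\geq1$. An instance of $\Gap_\gamma$ is a code together with a positive integer $d$. It is a yes-instance if the covering radius is at most $d$, and a no-instance if the covering radius is greater than $\gamma d$.
\end{definition}

For each kind of code, the exact problem $\Gap_1$ is in $\Pt$. The following argument from \cite{GMR} also applies to all three kinds.

\begin{lemma}\label{lem:AM}
$\Gap_2$ is in $\AM$. Hence it is not $\Pt$-hard, unless the polynomial hierarchy collapses.
\end{lemma}

\begin{proof}
Arthur sends a uniformly random word, and Merlin replies with a codeword within distance $d$. In a yes-instance he can always do so. In a no-instance, let $y$ be at distance greater than $2d$ from the code. For every word $x$, one of $x$ and $y-x$ is at distance greater than $d$ from the code, so Merlin fails with probability at least $1/2$. The last assertion holds because $\mathsf{coNP}\subseteq\AM$ implies a collapse \cite{BHZ}.
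\end{proof}

\subsection{Tools from complexity theory}

We reduce from the $\Pt$-complete problem \cite{Wra} of deciding the truth of a sentence
\begin{equation}\label{eq:sentence}
\Psi:\qquad \forall x\in\{0,1\}^N\ \exists y\ \ \varphi(x,y),
\end{equation}
where $N\geq1$ and $\varphi$ is a $3$-CNF formula. The three tools below are needed only in Section \ref{sec:ham}.

\begin{theorem}[Assignment testers \cite{Din}; see also \cite{BGHSV}]\label{thm:tester}
There are constants $w_0$ and $\beta_0\in(0,1)$, and a polynomial-time algorithm, with the following property. Given a Boolean circuit with input variables $\xi$, the algorithm outputs a nonempty list of constraints, each on at most $w_0$ Boolean variables taken from $\xi$ and from a set $\zeta$ of auxiliary variables. Every accepted input extends to an assignment satisfying all the constraints. If $\xi$ is at relative Hamming distance at least $\delta$ from every accepted input, where $0<\delta\leq1$, then every extension of $\xi$ violates at least a fraction $\beta_0\delta$ of them.
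\end{theorem}

We use this in the following standard form.

\begin{corollary}\label{cor:tester}
For all $\delta,\eps\in(0,1)$ there are an integer $w$ and a polynomial-time algorithm that turns a nondeterministic circuit with input variables $\xi$ into constraints $\psi_1,\ldots,\psi_T$, each on at most $w$ Boolean variables from $\xi$ and $\zeta$, such that the following hold.
\begin{itemize}
\item[(a)] Every accepted $\xi$ extends to an assignment satisfying all the constraints.
\item[(b)] If $(\xi,\zeta)$ satisfies more than $\eps T$ constraints, then $\xi$ is within relative distance $\delta$ of an accepted input.
\end{itemize}
\end{corollary}

\begin{proof}
Consider the deterministic circuit whose input consists of a witness and of enough copies of $\xi$ to fill at least half of the positions. It checks that the copies agree and that the witness is valid. Apply Theorem \ref{thm:tester} to it, substitute $\xi$ for each copy, and count the witness among the auxiliary variables. If $\xi$ is at distance greater than $\delta$ from every accepted input, then at least a fraction $\beta_0\delta/2$ of the constraints is violated. Now take the conjunctions of all $k$-tuples of constraints, where $(1-\beta_0\delta/2)^k\leq\eps$.
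\end{proof}

For a $D$-regular undirected multigraph, with loops allowed, let $\Gamma(v,1),\ldots,\Gamma(v,D)$ be the neighbours of the vertex $v$. Put $e(S,S')=|\{(v,t)\in S\times[D]:\Gamma(v,t)\in S'\}|$.

\begin{theorem}[Expanders; see \cite{AB,HLW}]\label{thm:exp}
For every $\eta>0$ there is a $D$ such that, for every $n\geq1$, one can construct in time polynomial in $n$ a $D$-regular multigraph on $n$ vertices in which all vertex sets $S,S'$ satisfy
\begin{equation}\label{eq:mix}
\left|e(S,S')-\frac{D|S||S'|}{n}\right|\leq\eta D\sqrt{|S||S'|}.
\end{equation}
\end{theorem}

\begin{theorem}[Guruswami--Sudan \cite{GS}, with the root finding of \cite{RR}]\label{thm:GS}
Given a finite field $F$, an integer $N\geq1$ and $p$ distinct points of $F^2$, one can list all polynomials of degree at most $N$ whose graphs contain more than $\sqrt{Np}$ of the points, deterministically and in time polynomial in $N$ and $|F|$.
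\end{theorem}

\section{Saturating systems of subspaces}\label{sec:sat}

The next definition includes rank-saturating systems as a special case.

\begin{definition}
A \emph{subspace system} in a finite-dimensional $\Fq$-space $Y$ is a family $\mW$ of subspaces, called its \emph{members}, that together span $Y$. Its \emph{saturation radius} $\rho(\mW)$ is the least $\rho$ such that every vector of $Y$ lies in a sum of at most $\rho$ members.
\end{definition}

All three covering radii are saturation radii. Part (a) below restates \cite[Theorems 2.3 and 2.5]{BBB}, and part (c) is the analogue of \cite[Corollary 2.6]{BBB}.

\begin{theorem}\label{thm:dict}
The following hold.
\begin{itemize}
\item[(a)] Let $\C\leq\Fm^n$ have a parity-check matrix $H$ of full row rank $k$, and let $\mU$ be the $\Fq$-span of the columns of $H$. Then $\rho_\rk(\C)=\rho(\{\lambda\,\mU:\lambda\in\Fm\})$. Equivalently, $\rho_\rk(\C)\leq\rho$ if and only if every $s\in\Fm^k$ lies in $E\,\mU$ for some $E\leq\Fm$ with $\dim_{\Fq}E\leq\rho$.
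\item[(b)] Let $B_1,\ldots,B_n:\Fq^c\to Y$ be linear maps whose images span $Y$, and put $W_\lambda=\langle B_1\lambda,\ldots,B_n\lambda\rangle$. Let $\C$ consist of the matrices in $\Fq^{c\times n}$ whose columns $M_1,\ldots,M_n$ satisfy $\sum_jB_jM_j=0$. Then $\rho_\rk(\C)=\rho(\{W_\lambda:\lambda\in\Fq^c\})$.
\item[(c)] Let $\mW$ be a subspace system in $\Fq^k$. Let $\C_\mW$ be the Hamming-metric code whose parity-check matrix has one column for each projective point contained in a member of $\mW$. Then $\rho_H(\C_\mW)=\rho(\mW)$.
\end{itemize}
\end{theorem}

\begin{proof}
In each case the cosets correspond to the syndromes, and a word has weight at most $\rho$ exactly when it is a sum of $\rho$ words of weight at most one. It suffices to see that the syndromes of the words of weight at most one form the union of the members. In (a) these words are $\lambda u$ with $\lambda\in\Fm$ and $u\in\Fq^n$, and their syndromes are $\lambda Hu$. In (b) they are $\lambda u^T$, with syndromes $\sum_ju_jB_j\lambda$. In (c) their syndromes are the scalar multiples of the columns.
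\end{proof}

We now describe systems whose radius is governed by a combinatorial problem.

\begin{definition}
Let $\Sigma$ be the point set of $\PG(h-1,q)$. A \emph{labelling problem} over $\Sigma$ consists of:
\begin{itemize}
\item a finite set $V$ of \emph{sites}, and pairwise disjoint finite sets $\mL_v$ of \emph{labels}, one for each $v\in V$;
\item a \emph{symbol} $\sigma(a)\in\Sigma$ for each label $a$;
\item a set of \emph{conflicts}, each of which is an unordered pair of labels at two distinct sites.
\end{itemize}
For $b\in\Sigma^V$, we let $\val(b)$ be the largest size of a set $X\subseteq V$ admitting labels $a_v\in\mL_v$, $v\in X$, such that $\sigma(a_v)=b_v$ for all $v\in X$ and no two of these labels form a conflict.
\end{definition}

Say that a conflict \emph{meets} $v$ if it contains a label from $\mL_v$. Take a copy $I_v$ of $\Fq^h$ for each site $v$, and a basis vector for each site $v$ and each conflict $\kappa$. Put
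\[
Y=\bigoplus_{v\in V}\bigl(\langle e_v\rangle\oplus I_v\bigr)\ \oplus\ \bigoplus_{\kappa}\langle e_\kappa\rangle .
\]
The \emph{system of the labelling problem} has, for each site $v$, the members $I_v$ and
\begin{align*}
Z_v&=\langle e_v\rangle\oplus\langle e_\kappa:\kappa\text{ meets }v\rangle,\\
W_a&=\langle e_v\rangle\oplus\sigma(a)\oplus\langle e_\kappa:\kappa\text{ meets }v,\ a\notin\kappa\rangle\qquad(a\in\mL_v),
\end{align*}
where $\sigma(a)$ is viewed as a subspace of $I_v$. We say that these members \emph{belong} to $v$.

\begin{theorem}\label{thm:label}
The system $\mW$ of a labelling problem satisfies
\[
\rho(\mW)=2|V|-\min_{b\in\Sigma^V}\val(b).
\]
\end{theorem}

\begin{proof}
Let $s\in Y$. For each $v$, choose a point $b_v$ containing the component of $s$ in $I_v$. Let $X$ and $(a_v)_{v\in X}$ attain $\val(b)$. Take the member $W_{a_v}$ for $v\in X$, and the two members $I_v$ and $Z_v$ for $v\notin X$. Their sum contains every $e_v$ and every $b_v$. It also contains every $e_\kappa$, because one of the two sites met by $\kappa$ either lies outside $X$ or has a label that is not in $\kappa$. Thus $s$ lies in a sum of $2|V|-\val(b)$ members.

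Conversely, let $b\in\Sigma^V$, choose a nonzero $s_v\in b_v\leq I_v$ for each $v$, and put
\[
s=\sum_v(e_v+s_v)+\sum_\kappa e_\kappa .
\]
Suppose that $s$ lies in the sum of a set of members. Only the members belonging to $v$ have a nonzero projection on $\langle e_v\rangle\oplus I_v$, so at least one of them is in the set. Let $X$ be the set of sites for which there is exactly one. For $v\in X$ the projection of that member contains $e_v+s_v$, so the member is $W_{a_v}$ for a label with $\sigma(a_v)=b_v$. If two of these labels formed a conflict $\kappa$, then the $e_\kappa$-coordinate would vanish on every member of the set, whereas it does not vanish on $s$. Hence $|X|\leq\val(b)$, and the set has at least $2|V|-|X|\geq2|V|-\val(b)$ members.
\end{proof}

\section{The rank metric}\label{sec:rank}

We begin with matrix codes. Their treatment is a model for the later constructions, and is also used in the proof for $\Fm$-linear codes.

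\begin{lemma}\label{lem:bil}
From a sentence $\Psi$ as in \eqref{eq:sentence} one can construct in polynomial time linear maps $B_1,\ldots,B_n:\Fq^c\to Y$, whose images span $Y$, such that the subspaces $W_\lambda=\langle B_1\lambda,\ldots,B_n\lambda\rangle$ have the following properties.
\begin{itemize}
\item[(a)] If $\Psi$ is true, then every $s\in Y$ lies in some $W_\lambda$ for which the first coordinate of $\lambda$ is $1$.
\item[(b)] If $\Psi$ is false, then some $s^*\in Y$ lies in no $W_\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
The vector $\lambda$ has a first coordinate $\lambda_0$, a coordinate $\lambda_z$ for each variable $z$ of $\Psi$, and two coordinates $\mu_i,\nu_i$ for each $i\in[N]$. To the literals $z$ and $\neg z$ we attach the linear forms $\ell_z=\lambda_z$ and $\ell_{\neg z}=\lambda_0-\lambda_z$. A \emph{test} is a set of linear forms, and $\lambda$ \emph{passes} it if one of the forms is nonzero at $\lambda$. We use the following tests:
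\begin{itemize}
\item[(T1)] $\{\lambda_0\}$, and $\{\lambda_z-a\lambda_0\}$ for each variable $z$ and each $a\in\Fq\setminus\{0,1\}$;
\item[(T2)] for each clause of $\varphi$, the set of forms attached to its literals;
\item[(T3)] $\{\mu_i,\ell_{x_i}\}$ and $\{\nu_i,\ell_{\neg x_i}\}$ for each $i\in[N]$.
\end{itemize}
Let $Y$ be the direct sum of a line $\langle e_\tau\rangle$ for each test $\tau$ and a copy $I_i$ of $\Fq^2$ for each $i\in[N]$. The maps $B_j$ are $\lambda\mapsto\ell(\lambda)e_\tau$, for each test $\tau$ and each $\ell\in\tau$, and $\lambda\mapsto(\mu_i,\nu_i)\in I_i$, for each $i$. Their images span $Y$, and
\[
W_\lambda=\langle e_\tau:\lambda\text{ passes }\tau\rangle\oplus\bigoplus_{i\in[N]}\langle(\mu_i,\nu_i)\rangle .
\]

\noindent(a) Let $s_i$ be the component of $s$ in $I_i$. Put $(\mu_i,\nu_i)=s_i$ if $s_i\neq0$, and $(\mu_i,\nu_i)=(1,1)$ otherwise. Put $x_i=1$ if $\mu_i=0$, and $x_i=0$ otherwise. Choose $y$ such that $\varphi(x,y)$ holds. Let $\lambda_0=1$, and let $\lambda_z\in\{0,1\}$ be the value of $z$. Then $\lambda$ passes every test, so $s\in W_\lambda$.

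\medskip

\noindent(b) Let $x^*$ be such that $\varphi(x^*,y)$ fails for all $y$. Put $s^*=\sum_\tau e_\tau+\sum_is_i$, where $s_i\in I_i$ is $(0,1)$ if $x_i^*=1$ and $(1,0)$ if $x_i^*=0$. If $s^*\in W_\lambda$, then $\lambda$ passes every test. By (T1), the ratios $\lambda_z/\lambda_0$ form a Boolean assignment $(x,y)$, and a literal is true exactly when its form is nonzero. By (T2), this assignment satisfies $\varphi$. If $x_i^*=1$ then $\mu_i=0$, and if $x_i^*=0$ then $\nu_i=0$. So (T3) gives $x=x^*$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:matrix}
Deciding whether a matrix code has covering radius at most $1$ is $\Pt$-complete. In particular, $\Gap_\gamma$ is $\Pt$-hard for matrix codes whenever $1\leq\gamma<2$.
\end{corollary}

\begin{proof}
Combine Lemma \ref{lem:bil} with Theorem \ref{thm:dict}(b), and take $d=1$.
\end{proof}

For $\Fm$-linear codes the members $\lambda\,\mU$ are all multiples of one subspace, and radius $1$ is easy to recognise. Indeed, for $k\geq1$ we have $\rho_\rk(\C)\leq1$ if and only if $\dim_{\Fq}\mU>m(k-1)$; compare \cite[Section 3]{BBB}. If this inequality holds, then $\mU$ meets every one-dimensional $\Fm$-subspace. If it fails, then the sets $\lambda\,\mU$ contain at most $(q^m-1)(q^{m(k-1)}-1)<q^{mk}-1$ nonzero vectors. The situation changes at radius $2$.

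\begin{theorem}\label{thm:rank}
For every fixed $\rho\geq2$, deciding whether an $\Fm$-linear rank-metric code has covering radius at most $\rho$ is $\Pt$-complete. Here $m$ is part of the input.
\end{theorem}

\begin{proof}
Let $B_1,\ldots,B_n:\Fq^c\to Y$ be given by Lemma \ref{lem:bil}. Put $m=\rho c+1$, write $\Fm=\Fq(\theta)$, and expand elements in the basis $1,\theta,\ldots,\theta^{m-1}$. For $e\in\Fm$, let
\begin{itemize}
\item $f(e)\in\Fq$ be the coefficient of $\theta^{m-1}$;
\item $\pi(e)\in\Fq^c$ be the vector of coefficients of $1,\theta,\ldots,\theta^{c-1}$;
\item $\pi'(e)\in\Fq^{\rho-1}$ be the vector of coefficients of $\theta^c,\theta^{2c},\ldots,\theta^{(\rho-1)c}$.
\end{itemize}
We apply $f$ to vectors coordinatewise. Put $A=\langle1,\theta,\ldots,\theta^{c-1}\rangle_{\Fq}$.

Let $n'=n+\rho-1$, and let $B_j=0$ for $n<j\leq n'$. Identify $Y\oplus(\Fq^{\rho-1})^{n'}$ with $\Fq^{k'}$. For $j\in[n']$, define $B'_j:\Fm\to\Fq^{k'}$ by
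\[
B'_j(e)=\bigl(B_j\pi(e);\ 0,\ldots,0,\pi'(e),0,\ldots,0\bigr),
\]
with $\pi'(e)$ in the $j$-th of the $n'$ slots. Every $\Fq$-linear functional on $\Fm$ has the form $e\mapsto f(eg)$. So we can compute $g_j\in\Fm^{k'}$ with $B'_j(e)=f(eg_j)$ for all $e$. Put $k=m-1+k'$ and
\[
\mU=A^k+\bigl\langle(0,g_1),\ldots,(0,g_{n'})\bigr\rangle_{\Fq}\ \leq\ \Fm^{m-1}\oplus\Fm^{k'}.
\]
Since $1\in A$, this space spans $\Fm^k$ over $\Fm$. Let $\C$ be the code whose parity-check matrix has an $\Fq$-basis of $\mU$ as its columns. For every $E\leq\Fm$ we have
\begin{equation}\label{eq:EU}
E\,\mU=(EA)^k+\Bigl\{\sum_{j}e_j(0,g_j):e_1,\ldots,e_{n'}\in E\Bigr\}.
\end{equation}
We show, using Theorem \ref{thm:dict}(a), that $\rho_\rk(\C)\leq\rho$ if and only if $\Psi$ is true.

\medskip

Suppose that $\Psi$ is true, and let $s\in\Fm^k$. The $m-1$ linear conditions $f(\alpha s_l)=0$, $l\in[m-1]$, have a nonzero solution $\alpha\in\Fm$. If $\alpha s\in E\,\mU$ then $s\in(\alpha^{-1}E)\,\mU$, so we may assume that $\alpha=1$. Write $f(s)=(0;s';t_1,\ldots,t_{n'})$, with $s'\in Y$ and $t_j\in\Fq^{\rho-1}$. By Lemma \ref{lem:bil}(a), there are $u_j\in\Fq$ and an element $\lambda\in A$ with constant coefficient $1$ such that $s'=\sum_ju_jB_j\pi(\lambda)$. Put
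\[
E=\langle\lambda,\theta^c,\theta^{2c},\ldots,\theta^{(\rho-1)c}\rangle_{\Fq}.
\]
The spaces $\theta^{ic}A$, for $1\leq i\leq\rho-1$, give the powers $\theta^c,\ldots,\theta^{\rho c-1}$. For $0\leq i<c$, the element $\lambda\theta^i$ is $\theta^i$ plus higher powers, with exponents at most $2c-2<\rho c$. Hence $EA=\ker f$.

Let $e_j\in E$ be the element with $\pi(e_j)=u_j\pi(\lambda)$ and $\pi'(e_j)=t_j$. Then $\sum_jB'_j(e_j)=(s';t_1,\ldots,t_{n'})$. Therefore $s-\sum_je_j(0,g_j)$ lies in $(\ker f)^k=(EA)^k$, and $s\in E\,\mU$ by \eqref{eq:EU}.

\medskip

Suppose that $\Psi$ is false, and let $s^*$ be as in Lemma \ref{lem:bil}(b). Let $t_1=\cdots=t_n=0$, and let $t_{n+1},\ldots,t_{n'}$ be a basis of $\Fq^{\rho-1}$. Choose $s\in\Fm^k$ whose first $m-1$ coordinates are $1,\theta,\ldots,\theta^{m-2}$ and which satisfies $f(s)=(0;s^*;t_1,\ldots,t_{n'})$. Assume that $s\in E\,\mU$ with $\dim E\leq\rho$.

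The first $m-1$ coordinates show that $\ker f\subseteq EA$. As $\dim EA\leq\rho c=m-1$, we get $EA=\ker f$. Applying $f$ to \eqref{eq:EU}, we find $e_1,\ldots,e_{n'}\in E$ with
\[
s^*=\sum_{j\in[n]}B_j\pi(e_j)\qquad\text{and}\qquad\pi'(e_j)=t_j\ \text{ for all }j\in[n'].
\]
Thus $\pi'$ maps $E$ onto $\Fq^{\rho-1}$, and its kernel on $E$ is spanned by a single element $e$, possibly zero. This kernel contains $e_1,\ldots,e_n$. Hence $s^*\in W_{\pi(e)}$, a contradiction.
\end{proof}

\begin{remark}
In the language of \cite{BBB}, it is $\Pt$-complete to decide whether a $q$-system is rank-$\rho'$-saturating for some $\rho'\leq2$. The case $\rho=2$ also shows that $\Gap_\gamma$ is $\Pt$-hard for $\Fm$-linear rank-metric codes whenever $1\leq\gamma<3/2$.
\end{remark}

\section{The Hamming metric}\label{sec:ham}

The system of Lemma \ref{lem:bil} is too large for its points to be listed. We replace it by the system of a labelling problem whose members have bounded dimension. By Theorem \ref{thm:label}, we need $\min_b\val(b)$ to be close to $|V|$ when $\Psi$ is true, and close to $0$ when $\Psi$ is false.

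\subsection{Encoding the universal variables}

The following lemma is a standard instance of list recovery by concatenation. We include the proof.

\begin{lemma}\label{lem:list}
For every integer $L\geq1$ and every $\eps\in(0,1)$ there is a $Q$ such that the following holds for every fixed alphabet $\Sigma$ with $|\Sigma|\geq Q$. For each $N\geq1$ there is a map $\Enc:\{0,1\}^N\to\Sigma^J$, with $J$ polynomial in $N$, such that, given sets $\Lambda_1,\ldots,\Lambda_J\subseteq\Sigma$ of size at most $L$, one can list in time polynomial in $N$ all $x$ with
\begin{equation}\label{eq:agree}
|\{j\in[J]:\Enc(x)_j\in\Lambda_j\}|\geq\eps J.
\end{equation}
\end{lemma}

\begin{proof}
Put $L'=\lceil4L/\eps\rceil$, let $Q\geq L'^2$ be a prime, and identify $\F_Q$ with a subset of $\Sigma$. Let $F$ be the smallest extension of $\F_Q$ with $|F|>4NL'/\eps^2$, and let $\Tr:F\to\F_Q$ be the trace. To $x$ we attach the polynomial $p_x\in F[Z]$ with coefficients $x_1,\ldots,x_N$, of degree less than $N$. We index the $J=|F|^2$ coordinates by $F^2$ and put
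\[
\Enc(x)_{(\alpha,\beta)}=\Tr(\beta\,p_x(\alpha)).
\]

Call $(\alpha,y)\in F^2$ \emph{heavy} if the set
\[
S_{\alpha,y}=\{(\beta,\Tr(\beta y)):\beta\in F,\ \Tr(\beta y)\in\Lambda_{(\alpha,\beta)}\}
\]
has at least $\eps|F|/2$ elements. For fixed $\alpha$, these sets lie in a common set of size at most $L|F|$, and any two of them share at most $|F|/Q$ elements. If $L'$ of the pairs $(\alpha,y)$ were heavy, the union of their sets would have size at least
\[
\left(\frac{L'\eps}{2}-\frac{L'^2}{2Q}\right)|F|\geq\left(2L-\frac12\right)|F|>L|F|,
\]
which is impossible. So there are at most $L'|F|$ heavy pairs in all, and we find them by exhaustive search.

If $x$ satisfies \eqref{eq:agree}, then $(\alpha,p_x(\alpha))$ is heavy for at least $\eps|F|/2$ values of $\alpha$. This number exceeds $\sqrt{NL'|F|}$, so $p_x$ is among the polynomials listed by Theorem \ref{thm:GS}. It remains to test \eqref{eq:agree} for each candidate.
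\end{proof}

\subsection{A construction from labelling problems}

Fix $\eps\in(0,1)$. We choose the following constants, in this order:
\begin{itemize}
\item $L=\lceil\eps^{-2}\rceil$;
\item $h$ such that the point set $\Sigma$ of $\PG(h-1,q)$ is large enough for Lemma \ref{lem:list} with $L$ and $\eps$;
\item $\delta=\eps/|\Sigma|$, and $w$ given by Corollary \ref{cor:tester} for $\delta$ and $\eps$;
\item $\eta=\eps^2/(w+|\Sigma|)$, and $D$ given by Theorem \ref{thm:exp}.
\end{itemize}

Let $\Psi$ be a sentence as in \eqref{eq:sentence}, and let $\Enc:\{0,1\}^N\to\Sigma^J$ be as in Lemma \ref{lem:list}. We read a vector $\xi\in\{0,1\}^{[J]\times\Sigma}$ as the sequence of sets $\Lambda_j=\{\sigma:\xi_{j,\sigma}=1\}$. Call $\xi$ \emph{accepted} if every $\Lambda_j$ has size at most $L$ and, for every $x$ satisfying \eqref{eq:agree}, there is a $y$ such that $\varphi(x,y)$ holds. By Lemma \ref{lem:list}, we can construct in polynomial time a nondeterministic circuit that recognises the accepted vectors: it lists these $x$ and guesses a $y$ for each. Let $\psi_1,\ldots,\psi_T$ be the constraints that Corollary \ref{cor:tester} produces from this circuit.

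\paragraph{Sites.} Put $V=[J]\times[T]$, and call $\{j\}\times[T]$ the \emph{$j$-th row}. The site $(j,i)$ \emph{reads} the variables $\xi_{j,\sigma}$, for $\sigma\in\Sigma$, and the variables of $\psi_i$. For each variable $z$ that is read by some site, let $V_z$ be the set of sites that read it. Then
\begin{equation}\label{eq:occ}
\sum_z|V_z|\leq(w+|\Sigma|)|V|.
\end{equation}
Using Theorem \ref{thm:exp}, we place a graph $G_z$ on each $V_z$, and a further graph on each row. The notation $\Gamma(v,t)$ will always refer to the graph on the row of $v$.

\paragraph{Labels.} A label at $v=(j,i)$ is a triple $(\alpha,\sigma,P)$, where $\alpha$ is an assignment to the variables read by $v$ that satisfies $\psi_i$, where $\sigma\in\Sigma$ is the symbol of the label, and where $P\subseteq[D]$ has size at most $\eps D$. The label is \emph{rare} if $\alpha(\xi_{j,\sigma})=0$. For a rare label we also require that $P$ contain every $t$ with $\Gamma(v,t)=v$.

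\paragraph{Conflicts.} Let $(\alpha,\sigma,P)$ and $(\alpha',\sigma',P')$ be labels at distinct sites $u$ and $v$. They form a conflict if one of the following holds, possibly after exchanging the two labels:
\begin{itemize}
\item[(C1)] $u$ and $v$ are adjacent in some $G_z$, and $\alpha(z)\neq\alpha'(z)$;
\item[(C2)] the first label is rare, $\sigma=\sigma'$, and $v=\Gamma(u,t)$ for some $t\notin P$.
\end{itemize}
Thus a rare label asserts that only the neighbours indexed by $P$ may share its symbol. Each site has a bounded number of labels and is met by a bounded number of conflicts, with bounds that depend only on $q$ and $\eps$.

\begin{lemma}\label{lem:yes}
If $\Psi$ is true, then $\val(b)\geq(1-2\eps)|V|$ for every $b\in\Sigma^V$.
\end{lemma}

\begin{proof}
Let $\Lambda_j$ be the set of symbols that $b$ takes at least $T/L$ times on the $j$-th row, so that $|\Lambda_j|\leq L$. As $\Psi$ is true, the corresponding vector $\xi$ is accepted. It therefore extends to an assignment $\omega$ that satisfies every $\psi_i$. Write $\omega_v$ for the restriction of $\omega$ to the variables read by $v$.

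Let $v$ be a site in the $j$-th row. If $b_v\in\Lambda_j$, give it the label $(\omega_v,b_v,\emptyset)$, which is not rare. Otherwise put
\[
P_v=\{t\in[D]:b_{\Gamma(v,t)}=b_v\}.
\]
Give $v$ the label $(\omega_v,b_v,P_v)$ if $|P_v|\leq\eps D$, and leave it unlabelled if not. There is no conflict of type (C1), since all labels come from $\omega$. There is none of type (C2), by the definition of $P_v$.

To count the unlabelled sites, fix $j$ and $\sigma\notin\Lambda_j$, and let $S$ be the set of sites $v$ in the $j$-th row with $b_v=\sigma$. Then $|S|<T/L\leq\eps^2T$, and \eqref{eq:mix} gives
\[
\sum_{v\in S}|P_v|=e(S,S)\leq(\eps^2+\eta)D|S|\leq2\eps^2D|S|.
\]
Hence at most $2\eps|S|$ sites of $S$ are unlabelled. Summing over $j$ and $\sigma$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:no}
If $\Psi$ is false, then $\val(b)\leq5\eps|V|$ for some $b\in\Sigma^V$.
\end{lemma}

\begin{proof}
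Let $x^*$ be such that $\varphi(x^*,y)$ fails for all $y$. Put $\sigma_j=\Enc(x^*)_j$, and let $b$ take the value $\sigma_j$ on the whole $j$-th row. Consider a set $X\subseteq V$ carrying labels that have the symbols prescribed by $b$ and contain no conflict.

We first extract a global assignment. For each $z$, split $X\cap V_z$ into two parts according to the value that the label gives to $z$. By (C1), no edge of $G_z$ joins the two parts. By \eqref{eq:mix}, the smaller part has at most $\eta|V_z|$ elements. Let $\omega(z)$ be the value given by the larger part, with ties broken arbitrarily, and remove the other part from $X$. Doing this for all $z$ leaves a set $X'$ on which every label agrees with $\omega$. By \eqref{eq:occ} and the choice of $\eta$,
\[
|X|\leq|X'|+\eps^2|V|.
\]
It now suffices to prove that $|X'|\leq4\eps|V|$.

If $(j,i)\in X'$, then $\omega$ satisfies $\psi_i$. So if $\omega$ satisfies at most $\eps T$ constraints, then $|X'|\leq\eps|V|$ and we are done. Otherwise, by Corollary \ref{cor:tester}(b), the part $\xi$ of $\omega$ differs from an accepted vector $\xi'$ in at most $\delta J|\Sigma|=\eps J$ positions. Since $\xi'$ is accepted, $x^*$ does not satisfy \eqref{eq:agree} for $\xi'$. That is, $\xi'_{j,\sigma_j}=1$ for fewer than $\eps J$ indices $j$. Hence $\xi_{j,\sigma_j}=1$ for at most $2\eps J$ indices, and the corresponding rows contain at most $2\eps|V|$ sites.

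Consider any other row, and let $S$ be its intersection with $X'$. All labels on $S$ are rare and have the same symbol. Let $v\in S$ have label $(\alpha,\sigma,P)$. By (C2) and the requirement on loops, every $t$ with $\Gamma(v,t)\in S$ lies in $P$. Together with \eqref{eq:mix}, this gives
\[
\left(\frac{|S|}{T}-\eta\right)D|S|\leq e(S,S)\leq\eps D|S|,
\]
so that $|S|\leq(\eps+\eta)T\leq2\eps T$. These rows therefore contribute at most $2\eps|V|$ sites to $X'$, and $|X'|\leq4\eps|V|$.
\end{proof}

\begin{theorem}\label{thm:main}
For every prime power $q$ and every constant $1\leq\gamma<2$, the problem $\Gap_\gamma$ is $\Pt$-hard for $q$-ary linear codes in the Hamming metric.
\end{theorem}

\begin{proof}
Choose a rational $\eps\in(0,1)$ with $2-5\eps>\gamma(1+2\eps)$. Given $\Psi$, construct the labelling problem above and its system $\mW$. There are $O(|V|)$ members, each of bounded dimension, so a parity-check matrix of $\C_\mW$ can be written down in polynomial time. By Theorems \ref{thm:dict}(c) and \ref{thm:label},
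\[
\rho_H(\C_\mW)=2|V|-\min_b\val(b).
\]
Put $d=\lfloor(1+2\eps)|V|\rfloor$. If $\Psi$ is true, then $\rho_H(\C_\mW)\leq d$ by Lemma \ref{lem:yes}. If $\Psi$ is false, then $\rho_H(\C_\mW)\geq(2-5\eps)|V|>\gamma d$ by Lemma \ref{lem:no}.
\end{proof}

\begin{remark}
Each coordinate of $Y$ is used by the members of at most two sites. So the parity-check matrices in the proof have row and column weights bounded in terms of $q$ and $\gamma$, and Theorem \ref{thm:main} holds already for such low-density matrices. The codes are projective, so the theorem applies equally to the saturation parameter of a point set in $\PG(k-1,q)$.
\end{remark}

\section{Conclusion}

We collect what is now known for a fixed prime power $q$.
\begin{itemize}
\item[(a)] In the Hamming metric, $\Gap_\gamma$ is $\Pt$-hard for every constant $1\leq\gamma<2$ (Theorem \ref{thm:main}) and lies in $\AM$ for $\gamma\geq2$ \cite{GMR}.
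\item[(b)] For matrix codes the threshold is again $2$, and covering radius $1$ is already $\Pt$-complete to recognise (Corollary \ref{cor:matrix} and Lemma \ref{lem:AM}).
\item[(c)] For $\Fm$-linear rank-metric codes, deciding whether the covering radius is at most $\rho$ takes polynomial time for $\rho=1$ and is $\Pt$-complete for every fixed $\rho\geq2$ (Theorem \ref{thm:rank}).
\end{itemize}
We have not determined the approximation threshold in case (c), where the factors $3/2\leq\gamma<2$ remain open. Nor do our results narrow the other gap left in \cite{GMR}, between the factors of order $\log\log n$ and $\log n$ for polynomial-time approximation in the Hamming metric.

\end{document}
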